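\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ca}{ca}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Sharp Bounds for Lattice Polytopes with Interior Lattice Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u_1=l$ and $u_{j+1}=u_j(u_j+1)$. We prove that if a lattice polytope $P\subset\R^d$ has an interior point in $l\Z^d$, then it has one with coefficient of asymmetry at most $u_d(u_d+2)/l-1$. This is best possible for all $d$ and $l$, as Pikhurko suggested.

As an application, we show that for all but finitely many pairs $(d,l)$, and every $k\ge1$, the largest volume of a lattice polytope with exactly $k$ such points is $(k+1)u_d^2/(d!\,l)$, and the maximizer is unique. In particular, the Zaks--Perles--Wills conjecture holds in all sufficiently large dimensions.
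\end{abstract}

\section{Introduction}

Let $P\subset\R^d$ be a \emph{lattice polytope}, that is, the convex hull of a finite subset of $\Z^d$. Fix an integer $l\ge1$ and write $I_l(P)=\inter(P)\cap l\Z^d$. The \emph{coefficient of asymmetry} $\ca(w,P)$ of an interior point $w$ is the largest ratio in which $w$ divides a chord of $P$. Pikhurko~\cite{Pik} proved that $I_l(P)$, if non-empty, contains a point with $\ca(w,P)\le 8d\,(8l+7)^{2^{2d+1}}$.

We determine the optimal bound. Define
\[ u_1=l,\qquad t_j=u_j+1,\qquad u_{j+1}=u_jt_j. \]
For $l=1$ the $t_j$ form the Sylvester sequence $2,3,7,43,\dots$. The numbers $l,t_1,t_2,\dots$ are pairwise coprime, and
\[ t_1\cdots t_j=\frac{u_{j+1}}l,\qquad \frac l{t_1}+\dots+\frac l{t_j}=1-\frac l{u_{j+1}}. \]
Theorem~\ref{th:ca} says that a non-empty $I_l(P)$ always contains a point with
\begin{equation}\label{eq:main} \ca(w,P)\le\frac{u_d(u_d+2)}l-1. \end{equation}

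It is convenient to work with the \emph{depth} $m(x)=m_P(x)$ of a point $x\in P$. This is the largest $\theta$ such that $x\in\theta v+(1-\theta)P$ for every $v\in P$, or equivalently for every vertex $v$. It is also the minimum of $f(x)$ over the affine functions with $f(P)=[0,1]$. So $m$ is concave, it is positive exactly on $\inter(P)$, and there $m=1/(1+\ca)$. In a simplex, $m$ is the smallest barycentric coordinate. By the Minkowski--Radon inequality, the centroid of $P$ has depth at least $1/(d+1)$.

The simplex $\Sigma_n=\conv\{0,t_1e_1,\dots,t_ne_n\}$ has $I_l(\Sigma_n)=\{(l,\dots,l)\}$. It follows that Pikhurko's simplex
\[ B_{d,l}=\conv\{t_1e_1,\dots,t_de_d,-e_d\} \]
has just two interior points in $l\Z^d$, namely $(l,\dots,l,0)$ and $(l,\dots,l,l)$. Both have depth $l/(u_d(u_d+2))$, so \eqref{eq:main} is sharp for all $d$ and $l$. That $B_{d,l}$ might be extremal, both among simplices and among all polytopes, was suggested in~\cite{Pik}.

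The best previous bounds that we know are due to Averkov, Kr\"umpelmann and Nill~\cite{AKN20}, for $l=1$. They obtained $(d+1)u_{d+1}-1$ for simplices and $d(2d+1)u_{2d+1}-1$ for polytopes, and they named the doubling of the index as the main obstacle in the area. When $|I_l(P)|=1$, the sharp bound $u_{d+1}/l-1$ follows from~\cite{AKN15} for $l=1$ and from the work of Ambro~\cite{Amb} in general.

As in \cite{Hen,LZ,Pik}, we move from one lattice point to another by `jumps'. The new feature is that we jump towards a deep point $x$ which need not be a lattice point. Then $d$ vertices suffice, and the dimension is not doubled. By varying $x$ we show that a counterexample to \eqref{eq:main} would contain a simplex of a very special arithmetic type. Such simplices are excluded in Section~\ref{se:simplex}.

We then turn to volumes. For $k\ge1$, let $p(d,k,l)$ be the largest volume of a lattice polytope $P\subset\R^d$ with $|I_l(P)|=k$. It is finite by results of Hensley~\cite{Hen} and of Lagarias and Ziegler~\cite{LZ}. The simplex
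\[ S_{d,k,l}=\conv\{0,t_1e_1,\dots,t_{d-1}e_{d-1},(k+1)u_de_d\} \]
of \cite{ZPW,LZ} gives $p(d,k,l)\ge(k+1)u_d^2/(d!\,l)$. The Zaks--Perles--Wills conjecture, as stated in~\cite{BK}, says that for $l=1$ and $d\ge3$ this simplex is a maximizer, and the only one unless $(d,k)=(3,1)$.

For $l=1$, the planar problem was solved by Scott~\cite{Sco}. The conjecture is known for simplices with $k=1$~\cite{AKN15} and for reflexive polytopes~\cite{BKN}. The case $d=3$ was recently completed by Liu, Tang, Tao and Zhang~\cite{LTTZ}. In general dimension, \cite{AKN20} gives the bound $(d+1)ku_d^2/d!$ for simplices, but only $(d(2d+1)u_{2d+1})^dk$ for polytopes.

In Theorem~\ref{th:rough} we deduce from \eqref{eq:main} that, for all $d$, $k$ and $l$,
\begin{equation}\label{eq:rough} p(d,k,l)\le 2^{5d^2}\,\frac{(k+1)u_d^2}{d!\,l}. \end{equation}
A closer study of the nearly extremal polytopes then gives Theorem~\ref{th:exact}: with finitely many exceptional pairs $(d,l)$,
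\begin{equation}\label{eq:exact} p(d,k,l)=\frac{(k+1)u_d^2}{d!\,l}\qquad\text{for all }k\ge1, \end{equation}
and every maximizer is equivalent to $S_{d,k,l}$. Here an \emph{equivalence} is an affine bijection preserving both $\Z^d$ and $l\Z^d$. This proves the Zaks--Perles--Wills conjecture for all large $d$. We do not compute the threshold, and the conjecture remains open in the finitely many dimensions $d\ge4$ below it.

Throughout, $\Vol$ denotes normalized volume, which is $n!\vol$ in $\R^n$. For a lattice simplex of lower dimension it is taken with respect to the lattice in the affine hull.

\section{Jumps and product--sum inequalities}

The tools of this section are essentially known. Minkowski's theorem was used in this way by Averkov~\cite{Ave}; see also \cite{Amb,AKN20}. The majorization argument is close to that of Soundararajan~\cite{Sou}. We prove the forms that we need.

Let $w=\mu x+\sum\alpha_iv_i\in l\Z^d$ be a convex combination of a point $x\in\R^d$ and lattice points $v_i$. Given numbers $q_i$ with sum $q$, the corresponding \emph{jump} of $w$ is
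\begin{equation}\label{eq:jump}
w'=w+l\sum q_i(w-v_i)=(lq+1)\mu x+\sum\bigl(\alpha_i+l(q\alpha_i-q_i)\bigr)v_i .
\end{equation}
It lies in $l\Z^d$ whenever $\sum q_i(w-v_i)\in\Z^d$, in particular when all $q_i$ are integers.

\begin{lemma}\label{lm:mink}
Let $\alpha_1,\dots,\alpha_n$ be real numbers with $r=1-\sum\alpha_i>0$, and let $\eta_1,\dots,\eta_n\in[0,1]$. Let $\Gamma$ be a lattice containing $\Z^n$ with index $D$. If $D\eta_1\cdots\eta_n>r$, then some non-zero $(q_1,\dots,q_n)\in\Gamma$ with sum $q\ge0$ satisfies $|q\alpha_i-q_i|<\eta_i$ for all $i$. If $\Gamma=\Z^n$, then $q\ge1$.
\end{lemma}
\begin{proof}
The linear map $(q_i)\mapsto(q\alpha_i-q_i)$ has determinant $\pm r$. Apply Minkowski's convex body theorem and change the sign if necessary. An integer solution with $q=0$ would be zero.
\end{proof}

\begin{lemma}\label{lm:major}
Let $b_1\ge\dots\ge b_n\ge0$ and $y_1,\dots,y_n>0$. Suppose that $\sum_{i\le s}b_i\le\sum_{i\le s}y_i$ for all $s$, with equality for $s=n$. Then $\prod b_i\ge\prod y_i$, with equality only if $b_i=y_i$ for all $i$.
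\end{lemma}
\begin{proof}
We have $b_n\ge y_n>0$. Summation by parts gives $\sum(y_i-b_i)/b_i\le0$. Now apply the arithmetic--geometric mean inequality to the numbers $y_i/b_i$.
\end{proof}

For a sequence $b_1\ge\dots\ge b_n\ge0$ write $r_s=1-l(b_1+\dots+b_s)$. Call the sequence \emph{admissible} if $b_1\cdots b_s\le r_s$ for $1\le s\le n$.

\begin{lemma}\label{lm:adm}
Let $(b_i)$ be admissible and let $1\le s\le n$. Suppose that $1=R_0>\dots>R_{s-1}>0$ and $r_i\ge R_i$ for $i<s$. Then
\begin{equation}\label{eq:R}
r_s\ge\frac{\Pi R_{s-1}}{l+\Pi},\qquad\text{where }\ \Pi=\prod_{i=1}^{s-1}\frac{R_{i-1}-R_i}l .
\end{equation}
Moreover, every admissible sequence satisfies
\begin{equation}\label{eq:syl}
r_s\ge\frac l{u_{s+1}}\qquad\text{and}\qquad b_1\cdots b_s\ge\frac l{u_s}\Bigl(\frac1{u_s}-\frac{r_s}l\Bigr),
\end{equation}
and $r_s=l/u_{s+1}$ only if $b_i=1/t_i$ for all $i\le s$.
\end{lemma}
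\begin{proof}
We have $r_s\ge b_1\cdots b_s\ge\Pi(R_{s-1}-r_s)/l$. The second inequality is trivial if $r_s\ge R_{s-1}$, and follows from Lemma~\ref{lm:major} otherwise. This gives \eqref{eq:R}. Induction on $s$ with $R_i=l/u_{i+1}$, for which $\Pi=l/u_s$, gives \eqref{eq:syl}. The last claim is the equality case of Lemma~\ref{lm:major} with $y_i=1/t_i$.
\end{proof}

\begin{lemma}\label{lm:push}
Let $x\in\R^d$ and $v_1,\dots,v_n\in\Z^d$. Suppose that some convex combination $\mu x+\sum lb_iv_i$ with $\mu>0$ lies in $l\Z^d$, and take one with the largest $\mu$. Then the $b_i$, in decreasing order, are admissible. In particular, $\mu\ge l/u_{n+1}$.
\end{lemma}
\begin{proof}
If $b_1\cdots b_s>r_s$, apply Lemma~\ref{lm:mink} with $\alpha_i=lb_i$ and $\eta_i=b_i$ for $i\le s$, and put $q_i=0$ for $i>s$. The jump \eqref{eq:jump} is then a convex combination with a larger $\mu$.
\end{proof}

\section{A special class of simplices}\label{se:simplex}

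The barycentric coordinates of a lattice point in a lattice simplex $S$ are multiples of $1/\Vol(S)$. Here we treat the case where every point of $I_l(S)$ has the least possible depth. Note that $u_d+2\ge2d$ for all $d$.

\begin{lemma}\label{lm:simplex}
Let $S\subset\R^d$ be a lattice simplex with $\Vol(S)=N$ and $I_l(S)\ne\emptyset$. If every point of $I_l(S)$ has a barycentric coordinate equal to $1/N$, then $lN\le u_d(u_d+2)$.
\end{lemma}
\begin{proof}
Put $u=u_d$ and $M=lN$, and suppose that $M>u(u+2)$. Multiply all barycentric coordinates by $N$. Take $w\in I_l(S)$ and number the vertices so that its coordinates are $a_0=1$ and $a_1\ge\dots\ge a_d$. A jump with integers $q_1,\dots,q_d$ and $q_0=0$ has coordinates $a_i'=(lq+1)a_i-Mq_i$.

\emph{Step 1.} As in \cite{AKN20}, we have
\begin{equation}\label{eq:akn}
\prod_{i=1}^s\frac{a_i-1}M\le1-\sum_{i=1}^s\frac{a_i}N\qquad(1\le s\le d),
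\end{equation}
since otherwise Lemma~\ref{lm:mink} gives a jump with all $a_i'>1$. So the numbers $(a_i-1)/M$ are admissible, and $r_{d-1}\ge l/u$ gives $a_d\ge M/u-d$. The case $s=1$ of \eqref{eq:akn} gives $a_1\le(M+1)/2$. As $w$ was arbitrary, every coordinate of every point of $I_l(S)$ either equals $1$ or lies in $[M/u-d,\,(M+1)/2]$.

\emph{Step 2.} We claim that no jump with $q\ge1$ and $q_d=0$ lies in $\inter(S)$. Suppose that one does; then $d\ge2$. Its coordinate $a_0'=lq+1$ exceeds $1$, so it is at least $u+3-d$ by Step~1. Hence
\[ a_d'\ge(u+3-d)(M/u-d). \]
Since $M/u\ge u+2+1/u$, we have $M/u-d\ge(M+1)/(2u)$, strictly if $d=3$. So $a_d'>(M+1)/2$ for $d\le3$. For $d\ge4$ we have $u\ge4d$, so $a_d'\ge9M/16>(M+1)/2$. Either way Step~1 is contradicted.

By the claim and Lemma~\ref{lm:mink}, the sequence $a_1/M,\dots,a_{d-1}/M$ is admissible. Therefore
\begin{equation}\label{eq:partial}
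\sum_{i=1}^sa_i\le\sum_{i=1}^s\frac M{t_i}\qquad(s<d).
\end{equation}
In particular $a_d\ge M/u-1$, and so $t_da_d-M\ge M/u-t_d>1$.

\emph{Step 3.} Let $j\ge1$ be the least index with $t_ja_j>M$. Consider the jump with $q_i=u_j/t_i$ for $1\le i<j$, with $q_j=1$, and with all other $q_i$ zero. It has $lq+1=t_j$ and $a_j'=t_ja_j-M$. If $j<d$, then $a_j'\ge1$, and Step~2 gives an index $1\le h<j$ with $a_h'\le0$. If $j=d$, then $a_0',a_d'\ge2$, and the hypothesis gives an index $1\le h<j$ with $a_h'\le1$.

Thus $j\ge2$. Also $(l,j)\ne(1,2)$, since in that case $q_1=q_2$ and so $a_1'\ge a_2'$. Hence $u_{j-1}\ge2$.

Put $Y_i=M/t_i-1$ for $i<d$ and $Y_d=M/u-2$. The inequality $a_h'\le1$ says that $a_h-1\le Y_h-Y_h/t_j$. Let $\tilde Y$ be obtained from $Y$ by moving the amount $Y_h/t_j$ from position $h$ to position $j$. By \eqref{eq:partial} and the choice of $j$, Lemma~\ref{lm:major} applies to $(a_i-1)_{i\ge1}$ and $\tilde Y$. Together with \eqref{eq:akn} for $s=d$, it gives
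\[ \Phi(M):=M\prod_{i=1}^d\frac{\tilde Y_i}M\le l . \]

Each $\tilde Y_i/M$ is a positive increasing function of $M$ for $M\ge M_0=u(u+2)$. So we get a contradiction once we show that $\Phi(M_0)\ge l$. At $M=M_0$ we have $Y_d=u$ and, as $\sum_{i<d}t_i\le u$,
\[ M_0\prod_{i=1}^d\frac{Y_i}{M_0}=l\prod_{i<d}\Bigl(1-\frac{t_i}{M_0}\Bigr)\ge l\,\frac{u+1}{u+2}. \]
We also have $t_hY_h=M_0-t_h\ge t_jY_j$ there, whether or not $j=d$. So passing from $Y$ to $\tilde Y$ multiplies the product by at least
\[ \Bigl(1-\frac1{t_j}\Bigr)\Bigl(1+\frac1{t_{j-1}}\Bigr)=1+\frac{u_{j-1}-1}{t_j}\ge\frac{u+2}{u+1}.\qedhere \]
\end{proof}

\section{From simplices to polytopes}

\begin{theorem}\label{th:ca}
Let $P\subset\R^d$ be a lattice polytope with $I_l(P)\ne\emptyset$. Then some $w\in I_l(P)$ satisfies \eqref{eq:main}, that is,
\[ m(w)\ge\gamma:=\frac l{u_d(u_d+2)}. \]
\end{theorem}
\begin{proof}
Suppose that all points of $I_l(P)$ have depth less than $\gamma$. Put $u=u_d$, $\kappa=1/(u+2)$ and $K=\{x\in P:m(x)\ge\kappa\}$. The set $K$ is convex. It contains the centroid $c$, and also $(d+1)\kappa c+(1-(d+1)\kappa)v$ for every $v\in P$. Hence each affine $f$ with $f(P)=[0,1]$ satisfies
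\begin{equation}\label{eq:half} \max_Kf\ge1-d\kappa\ge\tfrac12. \end{equation}
We shall also use the following fact.
\begin{itemize}
\item[$(*)$] No point of $l\Z^d$ is a convex combination of a point $x\in K$, taken with positive weight, and $d-1$ lattice points of $P$.
\end{itemize}
Indeed, by Lemma~\ref{lm:push} there would be such a point in which $x$ has weight at least $l/u$. Its depth would be at least $\kappa l/u=\gamma$.

\emph{Claim.} Let $w\in I_l(P)$ and $v_1,\dots,v_d\in P\cap\Z^d$. If the vectors $v_i-w$ are linearly independent and $w-c$ lies in their cone, then they form a basis of $\Z^d$.

To prove this, let $\phi$ be the affine function with $\phi(v_i)=0$ and $\phi(w)=1$. For $x\in K$ let
\[ X=\{p\in l\Z^d\cap\conv\{x,v_1,\dots,v_d\}:\phi(p)>0\}\subset I_l(P). \]
A point $p\in l\Z^d$ with $\phi(p)>0$ belongs to $X$ exactly when $x\in p+\cone\{p-v_1,\dots,p-v_d\}$. By $(*)$, the boundary of this cone misses the connected set $K$. So $X$ does not depend on $x\in K$. Taking $x=c$ shows that $w\in X$.

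Let $p$ be a vertex of $\conv X$ that maximizes $\phi$. If the claim fails, then
\[ D:=|\det(v_i-p)|=\phi(p)\,|\det(v_i-w)|\ge2. \]
Fix $x\in K$ and write $p=\mu x+\sum lb_iv_i$. By Lemma~\ref{lm:push}, the $b_i$ are admissible after reordering. Let $\Gamma$ consist of all $(q_i)$ with $\sum q_i(p-v_i)\in\Z^d$; it contains $\Z^d$ with index $D$.

If $D\prod b_i>\mu$, then Lemma~\ref{lm:mink} gives a jump $p'\in X$ with $p'\ne p$. For $q>0$ we get $\phi(p')>\phi(p)$. For $q=0$ the point $2p-p'$ lies in $X$ too. Both contradict the choice of $p$. Hence, by \eqref{eq:syl},
\[ \mu\ge2\prod b_i\ge\frac{2l}u\Bigl(\frac1u-\frac\mu l\Bigr), \]
which means that $\mu\ge2\gamma$. This holds for every $x\in K$, so \eqref{eq:half} gives $m(p)\ge\gamma$. This contradiction proves the claim.

Now take $w\in I_l(P)$ and a vertex $v$ with $w\notin\gamma v+(1-\gamma)P$. Extend the segment from $v$ through $w$ to the boundary of $P$, and apply Carath\'eodory's theorem in the face that it meets. We obtain a lattice simplex $S\subset P$, of some dimension $r\ge1$, which has $v$ as a vertex and $w$ in its relative interior. The coordinate of $w$ at $v$ is less than $\gamma$, so $N=\Vol(S)>1/\gamma$.

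Let $p\in l\Z^d$ be any point in the relative interior of $S$. Then $p\in I_l(P)$. Translate $p$ to the origin and let $W$ be the span of $S$. The vertices of $P$ positively span $\R^d/W$. So, modulo $W$, the vector $-c$ is a non-negative combination of $d-r$ vertices that are independent modulo $W$. The remainder lies in $W$, and is a non-negative combination of $r$ vertices of $S$. By the claim, these $d$ vectors form a basis of $\Z^d$, so the $r$ vertices of $S$ form a basis of $W\cap\Z^d$. Thus the coordinate of $p$ at the remaining vertex of $S$ is $1/N$.

Lemma~\ref{lm:simplex} now gives $N\le u_r(u_r+2)/l\le1/\gamma$, a contradiction.
\end{proof}

\section{Volume of lattice polytopes}\label{se:tower}

We project $P$ repeatedly along its longest lattice direction. Projections of this kind go back to Kannan and Lov\'asz~\cite{KL}. Nill and Ziegler~\cite{NZ} combined them with Pikhurko's theorem to study polytopes without interior lattice points.

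Let $P_d=P$, where $|I_l(P)|=k\ge1$. Given $P_n\subset\R^n$, let $L_n$ be the largest number such that $L_ne\in P_n-P_n$ for some non-zero $e\in\Z^n$. This $e$ is primitive, so after a change of basis $e=e_n$. Let $P_{n-1}$ be obtained from $P_n$ by deleting the last coordinate. From now on, a \emph{chord} of $P_n$ is a fibre of this projection. Its length is a concave function on $P_{n-1}$. Put $V_n=\Vol(P_n)$, with the convention that the point $P_0$ has $V_0=1$ and depth $1$.

\begin{lemma}\label{lm:tower}
\begin{itemize}
\item[(a)] $V_n\le nL_nV_{n-1}$, and $L_{n-1}\le2L_n$ for $n\ge2$.
\item[(b)] The chord over $x\in P_{n-1}$ has length at least $m(x)L_n$.
\item[(c)] Let $w$ lie on the chord over $x$, at distance $\delta$ from its nearer end, and let the chord have length $\ell>0$. Then $m(w)\ge m(x)\delta/\ell$.
\item[(d)] If moreover $w\in I_l(P_n)$, then $m(w)\ge1/V_n$ and $\delta\ge1/V_{n-1}$.
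\end{itemize}
\end{lemma}
\begin{proof}
The first inequality in (a) is Fubini's theorem. For the second, use the norm with unit ball $P_n-P_n$. Some vector $e_{n-1}+\theta e_n$ has norm $1/L_{n-1}$. Rounding $\theta$ to an integer gives $1/L_n\le1/L_{n-1}+1/(2L_n)$.

Part (b) follows from concavity. For (c), given $v\in P_n$, the chord contains a point $z\in m(x)v+(1-m(x))P_n$. The point $w$ is a convex combination of $z$, with weight $\delta/\ell$, and another point of the chord.

For (d), given a vertex $v$, the point $w$ lies in the relative interior of a lattice simplex in $P_n$ with vertex $v$. This simplex has normalized volume at most $V_n$, so $m(w)\ge1/V_n$. Finally, an end of the chord lies in a lattice $(n-1)$-simplex inside a facet. Its projection has normalized volume $N$ with $1\le N\le V_{n-1}$, so the last coordinate of that end is in $\frac1N\Z$.
\end{proof}

\begin{lemma}\label{lm:lift}
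Let $1\le j\le n\le d$ and $L_j\ge2\cdot8^nu_j$. Then $I_l(P_n)$ contains at least $\prod_{i=j}^nL_i/(2\cdot4^nu_j)$ points of depth at least $l/(2\cdot4^nu_j)$.
\end{lemma}
\begin{proof}
By Theorem~\ref{th:ca}, some point of $I_l(P_{j-1})$ has depth at least $\varepsilon=l/(2u_j)$; for $j=1$ this is our convention. Let $j\le i\le n$, and let $x\in I_l(P_{i-1})$ have depth at least $4^{j-i}\varepsilon$. The chord over $x$ has length
\[ \ell\ge4^{j-i}\varepsilon L_i\ge8^{j-i}\varepsilon L_j\ge8l. \]
Its middle half contains at least $\ell/(4l)\ge L_i/(2\cdot4^nu_j)$ points of $l\Z^i$, each of depth at least $4^{j-i-1}\varepsilon$. The lemma follows by induction on $i$.
\end{proof}

Put $G_n=2^{5n^2}\ge n!\,(2\cdot8^n)^n$. Since $V_i\le i!\,L_1\cdots L_i$ and $u_1\cdots u_i\le u_{i+1}/l$, for $i\le n$ we have
\begin{equation}\label{eq:short}
L_j<2\cdot8^nu_j\ \text{ for all }j\le i\quad\Longrightarrow\quad V_i\le G_nu_{i+1}/l .
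\end{equation}

\begin{theorem}\label{th:rough}
The bound \eqref{eq:rough} holds for all $d,k,l\ge1$.
\end{theorem}
\begin{proof}
Let $j$ be the least index with $L_j\ge2\cdot8^du_j$. If there is none, then $V_d\le2G_du_d^2/l$ by \eqref{eq:short}. Otherwise Lemma~\ref{lm:lift} gives $L_j\cdots L_d\le k(2\cdot4^du_j)^{d-j+1}$, whence
\begin{equation}\label{eq:long} V_d\le G_d\,k\,u_j^{d-j+2}/l. \end{equation}
For $j=d$ this suffices. For $j<d$ we have $u_j^{d-j+2}\le u_d^{3/2}$, because $u_d\ge u_j^{2^{d-j}}$.
\end{proof}

\section{Projections of nearly extremal polytopes}

Put $\Lambda_n=2^{20(n+2)^2}$, so that $\Lambda_{n+1}\le\Lambda_n^2$ for $n\ge1$. Call an index $n\ge1$ \emph{large} if $u_n\ge\Lambda_{n+2}^8$. If $n$ is large, then so is $n+1$. Every $n\ge19$ is large, and if $l\ge2^{4000}$, then every $n\ge1$ is large. In this section we assume that $d-1$ is large and
\begin{equation}\label{eq:big} V_d\ge(k+1)u_d^2/l. \end{equation}

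\begin{lemma}\label{lm:thin}
For every large $n\le d-1$:
\begin{itemize}
\item[(i)] all points of $I_l(P_n)$ have depth at most $\Lambda_nl/u_{n+1}$;
\item[(ii)] $L_n<2\cdot8^nu_n$ and $V_n\le G_nu_{n+1}/l$;
\item[(iii)] all chords of $P_n$ over points of $I_l(P_{n-1})$ have length at most $l(1+\Lambda_n^2/u_n)$.
\end{itemize}
\end{lemma}
\begin{proof}
First we show that (i) implies the rest. By (i) and Lemma~\ref{lm:lift}, $L_j<2\cdot8^nu_j$ for all $j\le n$. So \eqref{eq:short} gives (ii), and also $V_{n-1}\le G_nu_n/l$. A chord as in (iii), of length $\ell>l$, contains a point of $l\Z^n$ at distance at least $(\ell-l)/2$ from both ends. By Lemma~\ref{lm:tower}, this point has depth at least $(\ell-l)/(2\ell V_{n-1})$. Thus $(\ell-l)/\ell\le2\Lambda_nG_n/t_n$, which gives (iii).

We prove (i) by downward induction, together with the bound
\[ \nu_n:=\frac{u_{n+1}}{lV_n}\le2^{6(n+2)^2}. \]
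As $u_d>G_d^2$, the assumption \eqref{eq:big} rules out the case $j<d$ of \eqref{eq:long}. Hence $V_{d-1}\le G_du_d/l$ by \eqref{eq:short}, and so $L_d\ge(k+1)u_d/(dG_d)$. The chords over $I_l(P_{d-1})$ have length at most $(k+1)l$. By Lemma~\ref{lm:tower}(b), all points of $I_l(P_{d-1})$ have depth at most $dG_dl/u_d$. By Lemma~\ref{lm:tower}(d), $\nu_{d-1}\le dG_d$. This settles $n=d-1$.

Assume both claims for a large $n\ge2$. By (iii), every $x\in I_l(P_{n-1})$ satisfies
\[ \frac1{V_{n-1}}\le m(x)\le\frac{2l}{L_n}\le\frac{2nlV_{n-1}}{V_n}\le\frac{2nG_n\nu_nl}{u_n}\le\frac{\Lambda_{n-1}l}{u_n}. \]
This is (i) for $n-1$. It also shows that $V_n\le2nlV_{n-1}^2$, so $\nu_{n-1}\le\sqrt{2n\nu_n}\le2^{6(n+1)^2}$.
\end{proof}

The next lemma takes care of the indices that are not large.

\begin{lemma}\label{lm:base}
Fix $l$ and let $n=19$. If $d$ is sufficiently large, then \eqref{eq:big} implies that $P_n$ is equivalent to $\Sigma_n$.
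\end{lemma}
\begin{proof}
Suppose that there is a sequence of counterexamples with $d\to\infty$. Let $c$ be the centroid of $P_{d-1}$. There are affinely independent vertices $v_1,\dots,v_{d-1}$ of a facet such that $\conv\{c,v_1,\dots,v_{d-1}\}$ meets $I_l(P_{d-1})$. Take $w=\mu c+\sum lb_iv_i$ as in Lemma~\ref{lm:push}, with the $b_i$ decreasing. By Lemma~\ref{lm:thin},
\[ r_{d-1}=\mu\le d\,m(w)\le\Lambda_dl/u_d. \]
We use the same letters for these points and for their projections.

\emph{Step 1: the numbers $r_j$.} Suppose that $r_j\ge\rho l/u_{j+1}$, where $n\le j\le d-2$ and $1<\rho<u_j$. Put $R_i=l/u_{i+1}$ for $i<j$ and $R_j=\rho l/u_{j+1}$. For $s>j$, let $R_s=l/U_s$ be the lower bound on $r_s$ given by \eqref{eq:R}. Then
\[ U_{j+1}=\frac{u_{j+1}}\rho\Bigl(1+\frac{u_ju_{j+1}}{t_j-\rho}\Bigr)\le\theta u_{j+2},\qquad\text{where }\ \theta=\frac{u_j}{\rho(t_j-\rho)}<1. \]
For $s>j$ we have $\prod_{i\le s}(R_{i-1}-R_i)/l=R_s$, and so $U_{s+1}=U_s(U_s+1)$. The function $(z^2-z+1)/z^2$ increases for $z\ge2$, so
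\[ \frac{U_{s+1}+1}{t_{s+2}}\le\Bigl(\frac{U_s+1}{t_{s+1}}\Bigr)^2. \]
Since $U_{d-1}\ge l/\mu\ge u_d/\Lambda_d$, we conclude that
\[ \frac{\theta u_{j+2}+1}{t_{j+2}}\ge\Lambda_d^{-2^{j+2-d}}\ge\frac1{\Lambda_{j+2}} . \]
For fixed $j$ the middle term tends to $1$, so $r_j\to l/u_{j+1}$ as $d\to\infty$. For $\rho=4\Lambda_{j+2}$ we have $\theta\le2/\rho$, and the inequality fails. Together with the bound on $\mu$, this gives
\begin{equation}\label{eq:rj} r_j\le4\Lambda_{j+2}\,l/u_{j+1}\qquad(n\le j\le d-1). \end{equation}

\emph{Step 2: independence.} We show that $w,v_1,\dots,v_j$ are affinely independent in $P_j$ for $n+1\le j\le d-1$. This is clear for $j=d-1$. Assume it for some $j\ge n+2$, and project to $P_{j-1}$. Let $q$ be the signed normalized volume of $(v_1,\dots,v_j)$, and let $q_i$ be the same with $v_i$ replaced by $w$. The integers $q_i$ have sum $q$ and are not all zero.

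We have $w=\sum_{i\le j}lb_iv_i+r_jy$ with $y\in P_{j-1}$. By multilinearity, \eqref{eq:rj}, Lemma~\ref{lm:thin}(ii) and \eqref{eq:syl},
\[ |qlb_i-q_i|\le r_jV_{j-1}\le\frac{4\Lambda_{j+2}G_{j-1}}{t_j}<\frac1{2u_{j-1}}\le\frac{r_{j-2}-r_{j-1}}l=b_{j-1}. \]
So $q\ne0$, and we may assume that $q\ge1$. If $q_j=0$, then the jump given by $q_1,\dots,q_{j-1}$ in $P_{d-1}$ contradicts the maximality of $\mu$. Thus $q_j\ne0$, as required.

\emph{Step 3: a copy of $\Sigma_n$.} Up to affine automorphisms of $\Z^{n+1}$, there are only finitely many full-dimensional lattice polytopes of bounded volume \cite[Theorem~2]{LZ}. So, passing to a subsequence, we may regard $(P_{n+1},w,v_1,\dots,v_{n+1})$ as a fixed configuration. By Step~1 and Lemma~\ref{lm:adm}, $b_i\to1/t_i$ for $i\le n+1$. The points $(w-\sum_{i\le n+1}lb_iv_i)/r_{n+1}$ lie in $P_{n+1}$. Hence so does their limit, which is $v_{n+1}+t_{n+1}z$ for the lattice vector
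\[ z=\frac{u_{n+1}}l\,w-\sum_{i\le n}\frac{u_{n+1}}{t_i}\,v_i-v_{n+1}. \]
By Step~2, $z\ne0$. Since $L_n<t_{n+1}$, the projection of $z$ to $\Z^n$ is zero. So the chord of $P_{n+1}$ over $v_{n+1}$ has length at least $t_{n+1}$. Also $v_1,\dots,v_{n+1}$ are affinely independent in $P_n$, and we can choose affine coordinates on $\R^n$ in which $v_{n+1}=0$, $v_i=t_ie_i$ and $w=(l,\dots,l)$.

Now $P_n\supset\Sigma_n$. The original lattice becomes a lattice $\Gamma$ containing $w$ and all $t_ie_i$, so $\Gamma\supset\Z^n$ by coprimality. The original sublattice becomes $w+l\Gamma$. By Lemma~\ref{lm:thin}(ii), $[\Gamma:\Z^n]\le G_n$, and all points of $P_n$ have barycentric coordinates at most $G_n$ with respect to $\Sigma_n$.

\emph{Step 4: $\Gamma=\Z^n$ and $P_n=\Sigma_n$.} Put $\tau=1/(G_nt_n)$. No interior point of $P_n$ in $w+l\Gamma$ can be a convex combination of points of $P_n$ in which $0$ has weight at least $(1+\tau)l/u_{n+1}$. Indeed, the chord over it would be longer than $(1+\tau)l$, contrary to Lemma~\ref{lm:thin}(iii).

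If $\Gamma\ne\Z^n$, take a non-zero $g\in\Gamma\cap(-1,0]^n$. Some coordinate of $g$ is at most $-1/G_n$, so $w+lg$ is such a point. Hence $\Gamma=\Z^n$.

The point $(l,\dots,l,0,lt_j,\dots,lt_j)$, with the zero in position $j$, lies in the relative interior of the facet $x_j=0$ of $\Sigma_n$. It gives weight $t_jl/u_{n+1}$ to the vertex $0$, so it is not interior to $P_n$. Hence $x_j\ge0$ on $P_n$ for all $j$.

Finally, suppose that a vertex $v$ of $P_n$ has a negative barycentric coordinate at $0$. This coordinate is then at most $-l/u_{n+1}$. Write $w$ as an affine combination of $v$, with weight $\tau$, and the vertices of $\Sigma_n$. The weight of $t_ie_i$ is at least $l/t_i-\tau G_n\ge0$, and the weight of $0$ is at least $(1+\tau)l/u_{n+1}$. This is again impossible. So $P_n=\Sigma_n$, contrary to the choice of our sequence.
\end{proof}

\section{$p(d,k,l)$ for large $d$ or $l$}

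We need a standard consequence of the Brunn--Minkowski inequality. Low-dimensional cases of it, and of the shearing argument at the end of this section, are also used in~\cite{LTTZ}.

\begin{lemma}\label{lm:pyr}
Let $F\subset\R^{a+1}$ be a convex body whose first coordinate ranges over a segment of length $\ell$. Let $F'$ be its section at distance $\delta\in(0,\ell/2]$ from an end of the segment. Then
\[ \Vol(F)\le\ell\,(\ell/\delta)^a\Vol(F'). \]
Equality holds for pyramids with base parallel to $F'$ and apex at distance $\delta$ from the hyperplane of $F'$. If $a\ge2$, or if $a=1$ and $\delta<\ell/2$, it holds only for these.
\end{lemma}
\begin{proof}
The case $a=0$ is trivial. Otherwise, the $a$-th root of the volume of the sections is concave. So it is bounded by an affine function $h\ge0$ that agrees with it at $F'$. Among such $h$, the integral of $h^a$ is largest, by convexity, when $h$ vanishes at the nearer end. This gives the bound. Under the last hypothesis, equality forces the root to be such a function. Then $F$ has the same volume as the pyramid over its last section with apex at the other end, and so equals it.
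\end{proof}

\begin{theorem}\label{th:exact}
Suppose that $l\ge2^{4000}$, or that $d$ exceeds a suitable absolute constant. Then \eqref{eq:exact} holds, and every maximizer is equivalent to $S_{d,k,l}$.
\end{theorem}
\begin{proof}
The case $d=1$ is trivial. Let $d\ge2$ and let $P$ satisfy \eqref{eq:big}. We show that $P$ is equivalent to $S_{d,k,l}$. If $l<2^{4000}$, we use Lemma~\ref{lm:base} to redefine the lowest projections so that $P_j=\Sigma_j$ for $j\le19$. This does not affect Lemma~\ref{lm:tower}(d), which holds for any direction of projection.

Take $w_d\in I_l(P)$ and let $w_j$ be its projection to $P_j$. Let $\ell_j$ be the length of the chord of $P_j$ through $w_j$, and let $\delta_j$ be the distance from $w_j$ to its nearer end. Clearly $\ell_d\le(k+1)l$. Apply Lemma~\ref{lm:pyr} to the fibres of $P_n$ over $w_0,w_1,\dots,w_{n-1}$ in turn. This gives
\begin{equation}\label{eq:prod} V_n\le A_n:=\prod_{j=1}^n\ell_j(\ell_j/\delta_j)^{n-j}. \end{equation}
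With $C_n=\prod_{j\le n}\ell_j/\delta_j$ we have $A_0=C_0=1$ and $A_n=\ell_nA_{n-1}C_{n-1}$.

Call $j$ \emph{simple} if $w_j$ is the only point of $I_l(P_j)$ on its chord. Every index that is not large is simple. For simple $j$ we have $\ell_j\le l+\delta_j$ and $1/A_{j-1}\le\delta_j\le l$. Put $E_j=C_j(lA_j+1)$. Since $(l+\delta)^2/\delta$ strictly decreases on $(0,l]$, a simple $j$ satisfies
\[ A_jC_j\le E_{j-1}^2,\qquad C_j\le E_{j-1},\qquad lE_j\le lE_{j-1}(lE_{j-1}+1). \]
As $lE_0=u_2$, it follows that
\begin{equation}\label{eq:AC} A_jC_j\le u_{j+1}^2/l^2\qquad\text{if $1,\dots,j$ are simple.} \end{equation}
Equality forces $\delta_i=1/A_{i-1}$ and $\ell_i=l+\delta_i$ for all $i\le j$, and hence $A_i=C_i=u_{i+1}/l$.

\emph{Case 1: some $j\le d-1$ is not simple.} Take the least such $j$. It is large, so by Lemma~\ref{lm:thin} the chords of $P_i$ over $I_l(P_{i-1})$ have length at most $1.01l$ for $j\le i<d$. For $i=d$ the bound is $(k+1)l$. Let $\bar\ell$ be the bound for $i=j+1$. Put $\ell_i^*=1.03l$ for $j\le i<d$ and $\ell_d^*=1.03(k+1)l$. We claim that, for $n>j$,
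\begin{equation}\label{eq:gain}
V_n\le\tfrac12A_{j-1}C_{j-1}^{n-j+1}\prod_{i=j}^n\ell_i^*(\ell_i^*V_{i-1})^{n-i}.
\end{equation}
Without the factor $\frac12$ this follows from \eqref{eq:prod}, also for $n=j$. We gain the factor by treating the steps $j$ and $j+1$ together.

Parametrize the chord through $w_j$ by $s\in[0,\ell_j]$, so that $w_j$ is at $s_1$ and a second point of $I_l(P_j)$ is at $s_1+l$. Both are at distance at least $\delta=1/V_{j-1}$ from the ends, so $2\delta\le0.01l$. Put $\sigma=(s+2\delta)/\ell_j^*\in[0,1]$ and $H=\ell_j^*V_{j-1}$. A concave function $\varphi\ge0$ on the chord is at most $\varphi(s_1)s/\delta$ for $s\ge s_1$, and at most $2\varphi(s_1)$ for $s\le s_1$. By this and the symmetric statement,
\begin{equation}\label{eq:tent}
\varphi(s)\le\varphi(s_1)H\sigma\qquad\text{and}\qquad\varphi(s)\le\varphi(s_1+l)H(1-\sigma).
\end{equation}

Let $F$ be the two-dimensional fibre of $P_{j+1}$ over $w_{j-1}$. By \eqref{eq:tent}, its chord over $s$ has length at most $\bar\ell H\min(\sigma,1-\sigma)$. Put $a=n-j-1$. By Brunn--Minkowski, there is an affine $h\ge0$ on $F$ with $h(w_{j+1})=1$ such that the fibre of $P_n$ over any $x\in F$ has at most $h(x)^a$ times the volume of the fibre over $w_{j+1}$. (For $a=0$ take $h=1$.)

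The slope of $h$ along the chords has absolute value $\zeta\le1/\delta_{j+1}\le V_j$. The maximum of $h$ on the chord over $s$ is concave in $s$, so by \eqref{eq:tent} it is at most $(1+\zeta\bar\ell)H\sigma$. At distance $y\le\bar\ell H\sigma$ from the end where this maximum is attained, we therefore have
\[ h\le H\sigma+\zeta(\bar\ell H\sigma-y)\le V_j(\ell_{j+1}^*H\sigma-y). \]
Here we used $1/V_j\le m(w_j)\le\delta_j/\ell_j\le0.01$. Since
\[ \int_0^1\!\!\int_0^{\min(\sigma,1-\sigma)}(\sigma-y)^a\,dy\,d\sigma=\frac1{2(a+1)(a+2)}, \]
the ratio of the normalized volumes of the fibres of $P_n$ over $w_{j-1}$ and $w_{j+1}$ is at most
\[ (a+1)(a+2)\int_Fh^a\le\tfrac12\,\ell_j^*H^{a+1}\cdot\ell_{j+1}^*(\ell_{j+1}^*V_j)^a. \]
Using this in place of the factors $j$ and $j+1$ of \eqref{eq:prod} proves \eqref{eq:gain}.

Put $A_{j-1}^*=A_{j-1}$ and $C_{j-1}^*=C_{j-1}$. For $i\ge j$ put $A_i^*=C_i^*=\ell_i^*A_{i-1}^*C_{i-1}^*$, except that $A_{j+1}^*$ is half of this value. By \eqref{eq:gain} and induction, $V_n\le A_n^*$ for $n\ge j-1$. The numbers $Z_i=l^2A_i^*C_i^*/u_{i+1}^2$ satisfy $Z_{j-1}\le1$ by \eqref{eq:AC}. For $j\le i<d$ they satisfy $Z_i\le1.03^2Z_{i-1}^2$, with an extra factor $\frac12$ when $i=j+1$. So $Z_j<1.061$, and $Z_i<0.6$ for $j<i<d$. Whether or not $j=d-1$, we get $V_d\le A_d^*<0.7(k+1)u_d^2/l$. This contradicts \eqref{eq:big}.

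\emph{Case 2: all $j\le d-1$ are simple.} By \eqref{eq:AC},
\[ V_d\le\ell_dA_{d-1}C_{d-1}\le(k+1)u_d^2/l. \]
This proves \eqref{eq:exact}, and by \eqref{eq:big} equality holds throughout. So $\ell_d=(k+1)l$, while $\delta_j=l/u_j$ and $\ell_j=l+\delta_j$ for $j<d$. Here $\delta_j<\ell_j/2$ unless $l=j=1$, in which case $d-j\ge2$. So the fibres of $P$ over $w_0,\dots,w_{d-2}$ are pyramids as in Lemma~\ref{lm:pyr}. Their projections are such pyramids too, and hence
\[ V_j=A_j=\ell_ju_j^2/l^2\qquad(1\le j\le d). \]

We now show by induction that, up to equivalence, $P_j=\Sigma_j$ for $j<d$ and $P_d=S_{d,k,l}$. Assume that $P_{j-1}=\Sigma_{j-1}$, so that $w_{j-1}=(l,\dots,l)$. Let $f$ be an affine majorant of the chord length of $P_j$ with $f(w_{j-1})=\ell_j$. The smallest barycentric coordinate of $w_{j-1}$ is $l/u_j$. Summing over the vertices $v$ of $\Sigma_{j-1}$, we get
\[ V_j\le V_{j-1}\sum_vf(v)\le V_{j-1}\ell_ju_j/l=A_j. \]
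So the chord length equals $f$, and $f$ vanishes at all vertices other than $0$. (If $l=1$ and $j=2$, we may first have to reflect $\Sigma_1=[0,2]$.)

Thus $P_j$ lies between the graphs of two affine functions. One of them takes a value in $l\Z$ at $w_{j-1}$: for $j<d$ because $\ell_j-\delta_j=l$, and for $j=d$ because the chord has length $(k+1)l$ and at most $k$ points of $I_l(P)$. This function is integral at the vertices of $\Sigma_{j-1}$, so it has the form $c_0+\sum c_ix_i/t_i$ with integers $c_i$. From $c_0+l\sum c_i/t_i\in l\Z$ and coprimality we get $t_i\mid c_i$ and $l\mid c_0$. So subtracting it from $x_j$ is an equivalence. After a possible change of sign of $x_j$,
\[ P_j=\conv\{0,t_1e_1,\dots,t_{j-1}e_{j-1},(\ell_ju_j/l)e_j\}, \]
which completes the induction.
\end{proof}

\noindent{\bf Remark.} By Theorems~\ref{th:rough} and~\ref{th:exact}, there is an absolute constant $C$ such that $p(d,k,l)\le C\vol(S_{d,k,l})$ for all $d$, $k$ and $l$. Some exceptions to \eqref{eq:exact} are unavoidable, since $p(2,1,1)=9/2$ by~\cite{Sco}.

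\end{document}
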